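\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{question*}{Question}
\newtheorem*{introReider}{Theorem~\ref{thm:reider}}
\newtheorem*{introCurves}{Theorem~\ref{thm:curves}}
\newtheorem*{introCovering}{Theorem~\ref{thm:covering}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rmH}{\mathrm{H}}
\DeclareMathOperator{\mult}{mult}
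\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\covgon}{cov.gon}

\title{Adjoint series and the separation of many points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a smooth complex projective variety $X$ of dimension $n$, let $H$ be an ample divisor of degree at least $\alpha$ on every curve. We prove that $K_X+dH$ separates any $(d-\delta)\alpha$ distinct points, where $\delta=n(n+1)\alpha$ in general and $\delta=n(n+1)$ if $H$ is globally generated. The coefficient of $d$ is optimal. This answers both parts of a question of Chen, Church and Zhao, whose bound had an error of order $\sqrt d$.

We apply this to a very general principally polarized abelian variety of large dimension $g$. For its curves of gonality at most $\exp(g^{1/9})$, we prove an inequality of Castelnuovo type in which the gonality appears only through its logarithm. As a consequence, smooth proper subvarieties of dimension at least $g/2+1$ have covering gonality greater than $\exp(g^{1/10})$.
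\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Given a line bundle $L$ on a smooth projective curve $C$, any $k$ points impose independent conditions on the adjoint series $|K_C+L|$ as soon as $\deg L>k$. On a surface, the theorems of Reider \cite{Rei} and Beltrametti--Sommese \cite{BS} show that if $L$ is nef and $L^2>4k$, then a failure to separate $k$ points is caused by a curve of small degree. In higher dimension the basic result is due to Angehrn and Siu \cite{AS}: if $H$ is ample on a smooth projective variety $X$ of dimension $n$, then $K_X+dH$ separates any $k$ distinct points for $d>nk+\binom n2$.

The regime in which $k$ is large has become important in the study of measures of irrationality, because a variety whose canonical series separates $k$ points cannot be covered by curves of gonality at most $k$. We refer to \cite{BDELU} and to the survey \cite{CM} for this subject. In their work on complete intersections, Chen, Church and Zhao show that if all curves on $X$ have degree at least $\alpha$, then $K_X+dH$ separates $(d-O(\sqrt d))\,\alpha$ points \cite[Thm.~C]{CCZ}. On a surface the error term is bounded, and they ask whether this remains true in every dimension.

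\begin{question*}[{\cite[Question~6.8]{CCZ}}]
Suppose that $H\cdot C\geq\alpha$ for every curve $C\subset X$. Is there a constant $\delta$, independent of $d$, such that $K_X+dH$ separates $(d-\delta)\alpha$ distinct points? Can $\delta$ be chosen in terms of $\alpha$, the volume of $H$ and the dimension of $X$ alone?
\end{question*}

\medskip

We answer both questions affirmatively, with an explicit constant that does not involve the volume. All varieties are defined over $\C$.

\begin{theorem}
\label{thm:main}
Let $X$ be a smooth projective variety of dimension $n$, let $H$ be an ample divisor, and let $U\subseteq X$ be open. Let $\alpha$ be a positive integer such that $H\cdot C\geq\alpha$ for every irreducible curve $C$ meeting $U$. Then $K_X+dH$ separates every set of at most
\[
(d-\delta)\,\alpha
\]
distinct points of $U$, where $\delta=n(n+1)\alpha$. One can take $\delta=n(n+1)$ if $H^{\dim V}\cdot V\geq\alpha$ for every irreducible subvariety $V$ of positive dimension meeting $U$. This holds, for instance, when $H$ is globally generated.
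\end{theorem}

When $U=X$ and $\alpha$ is the least degree of a curve, the number of points separated by $K_X+dH$ is therefore $\alpha d+O(1)$, see \S~\ref{sec:sharp}. Even for $\alpha=1$, the theorem replaces the term $nk$ in the bound of Angehrn and Siu by $k$.

Here is an outline of the argument. We follow the method of \cite{AS}, in the language of \cite{Kol, Kaw}, and cut down log canonical centers by adding singular divisors. Making a divisor singular at all of the roughly $d\alpha$ points on a two-dimensional center uses up a multiple of $H$ of order $\sqrt d$, and the same points may have to be treated again on a curve. We treat the points in blocks of bounded size. On a center of dimension at least two, a block costs at most $1/\alpha$ per point, which is the rate on a curve. A block that has been treated never reappears, and only one block is wasted in each dimension.

The proof also locates the obstruction when there are curves of small degree. For $\beta>0$, we define in \S~\ref{sec:reider} an explicit integer $b(\beta)$ which is independent of $d$.

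\begin{introReider}
Let $L$ be a divisor such that $L-dH$ is nef, and let $Z\subset U$ be a Cayley--Bacharach set for $K_X+L$. If $|Z|+b(\beta)<d\beta$, then there is an irreducible curve $C$ such that $H\cdot C<\beta$ and
\[
|Z\cap C|\left(\frac{\beta}{H\cdot C}-1\right)\geq d\beta-|Z|-b(\beta).
\]
\end{introReider}

\medskip

We then turn to a very general principally polarized abelian variety $(A,\theta)$ of dimension $g$. Pirola \cite{Pir} proved that $A$ contains no hyperelliptic curve if $g\geq3$. Voisin \cite{Voi} showed that the least gonality of a curve in $A$ tends to infinity with $g$, and Martin \cite{Mar} obtained the lower bound $2g/3+1$. A linear bound for the degree of irrationality of subvarieties is given in \cite{CMNP}.

The Castelnuovo--Severi inequality bounds the genus of a curve in $A$ by a constant times the product of its degree and its gonality. In a wide range, the gonality can be replaced by a power of its logarithm.

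\begin{introCurves}
There are absolute constants $c_0$ and $g_0$ with the following property. Let $(A,\theta)$ be very general of dimension $g\geq g_0$, and let $C\subset A$ be an irreducible curve whose normalization has genus $h$ and gonality $k\leq\exp(g^{1/9})$. Then
\[
h-1+k\;\leq\;c_0\,(\log k)^{9/2}\sqrt{\frac{\log g}{g}}\;(\theta\cdot C).
\]
\end{introCurves}

\begin{introCovering}
Let $(A,\theta)$ be very general of sufficiently large dimension $g$, and let $Y\subsetneq A$ be a smooth irreducible subvariety with $\dim Y\geq g/2+1$. Then $\covgon(Y)>\exp(g^{1/10})$.
\end{introCovering}

There are two steps. First, Theorem~\ref{thm:main} and the matroidal obstruction of Engel, de Gaay Fortman and Schreieder \cite{EGFSa, EGFSb} show that on a very general abelian variety $B$ of dimension $n$, a polynomial multiple of the polarization separates subschemes of exponential length. Second, we specialize $A$ to an abelian variety built from such factors and from lattices of Barnes--Wall type. On this variety, a few random projections of small degree distinguish the points of any family of finite subschemes, up to torsion. These theorems do not bound the gonality of all curves in $A$, see \S~\ref{sec:allcurves}.

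\section{Preliminaries on linear series and pairs}

This section fixes terminology and collects the facts on singularities of pairs that we need. General references are \cite{Kol} and \cite{Laz}. Throughout, $X$ is a smooth projective variety.

\subsection{Separation of points}
\label{sec:separation}
A line bundle $M$ \emph{separates} a finite subscheme $Z$ if $\rmH^0(X,M)\to\rmH^0(Z,M|_Z)$ is surjective. A nonempty finite set $Z$ is a \emph{Cayley--Bacharach set} for $M$ if every section that vanishes at all points of $Z$ but one also vanishes at the last. A minimal set that is not separated is a Cayley--Bacharach set.

We call $M$ \emph{$k$-separating} if it separates every subscheme of length at most $k$. This is usually called $(k-1)$-very ampleness. It amounts to the surjectivity of maps of vector bundles on Hilbert schemes, so it persists under extension of the ground field. An external product of $k$-separating line bundles is $k$-separating, since a finite subscheme of a product is contained in the product of its images.

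The \emph{covering gonality} $\covgon(X)$ is the least $k$ such that $X$ is covered by a family of irreducible curves whose normalizations have gonality $k$. If $\nu\colon C\to X$ is the normalization of a general member of a covering family, then
\begin{equation}
\label{eq:adjunction}
K_C\sim\nu^*K_X+R\quad\text{with } R \text{ effective},
\end{equation}
see \cite[\S~1]{BDELU}.

\subsection{Log canonical centers}
Let $D$ be an effective $\Q$-divisor. Denote by $a(E;D)$ the log discrepancy of a prime divisor $E$ over $X$. We say that $D$ is \emph{log canonical} (respectively, \emph{klt}) at $x$ if $a(E;D)\geq0$ (respectively, $a(E;D)>0$) for every $E$ whose center contains $x$.

Suppose that $D$ is log canonical at $x$. A \emph{log canonical center} through $x$ is the center of such an $E$ with $a(E;D)=0$. By convention, $X$ itself is also a log canonical center. By \cite[Prop.~1.5]{Kaw}, one of the log canonical centers through $x$ is contained in all the others. We denote it by $W_x(D)$.

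\begin{lemma}
\label{lem:threshold}
Suppose that $D$ is log canonical at $x$, let $W=W_x(D)$, and let $G$ be an effective $\Q$-divisor.
\begin{enumerate}
\item If the support of $G$ contains $W$, then $D+tG$ is not log canonical at $x$ for any $t>0$.
\item Otherwise, the threshold $c_x=\sup\{t\mid D+tG\text{ is log canonical at }x\}$ is a positive rational number or $\infty$. For $0\leq t<c_x$ we have $W_x(D+tG)=W$. If $c_x<\infty$, then $D+c_xG$ is log canonical at $x$ and $W_x(D+c_xG)\subsetneq W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We only consider divisors $E$ whose center contains $x$. The formula $a(E;D+tG)=a(E;D)-t\ord_E(G)$ gives (1).

In case (2), the support of $G$ contains no log canonical center through $x$, so $a(E;D)=0$ implies $\ord_E(G)=0$. Computing on a log resolution, we see that $c_x$ is positive, and that it is rational and attained if it is finite. For $t<c_x$, the formula shows that $a(E;D+tG)=0$ if and only if $a(E;D)=0$. For $t=c_x$, the variety $W$ is still a log canonical center, and there is a new one inside the support of $G$.
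\end{proof}

\subsection{Multiplier ideals}
The multiplier ideal $\cJ(D)$ vanishes exactly where $D$ is not klt. Nadel's theorem states that $\rmH^1(X,\cO(K_X+L)\otimes\cJ(D))=0$ if $L-D$ is ample. Likewise, if $\mathfrak b\neq0$ is an ideal sheaf, $\mathfrak b\otimes\cO(M)$ is globally generated and $L-cM$ is ample, then $\rmH^1(X,\cO(K_X+L)\otimes\cJ(\mathfrak b^c))=0$. Skoda's theorem gives $\cJ(\mathfrak b^{\dim X})\subseteq\mathfrak b$. See \cite[\S\S~9.4 and 9.6]{Laz}.

\subsection{Creating singularities on a center}
The next lemma is the limiting argument of Angehrn and Siu, applied to several points. We give the proof because the exact constant matters.

\begin{lemma}
\label{lem:block}
Let $H$ be ample, and let $W=W_x(D)$ have dimension $e\geq1$. Let $S\subset W$ be a nonempty finite set, and let $\gamma>0$ be a rational number with
\[
\gamma^e\,(H^e\cdot W)>e^e\,|S|.
\]
Then there is an effective $\Q$-divisor $G\equiv\gamma H$, whose support does not contain $W$, such that $D+G$ is not log canonical at any point of $S$.
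\end{lemma}

\begin{proof}
We first find a dense open subset $W^\circ$ of the smooth locus of $W$ with the following property: if $y\in W^\circ$ and $G$ is an effective $\Q$-divisor not containing $W$ with $\mult_y(G|_W)>e$, then $D+G$ is not log canonical at $y$.

If $W=X$, it is enough to blow up $y$. Otherwise, choose a log resolution $\mu\colon X'\to X$ and write $K_{X'}+D'=\mu^*(K_X+D)$, in such a way that $D'$ has a component $E$ of coefficient $1$ with $\mu(E)=W$. Choose $W^\circ$ so that, over it, $E\to W$ is smooth and no component of a fiber lies in another component of $D'$. A component $F$ of the fiber over $y$ has codimension $e$ in $E$, and $\mu^*G|_E$ has multiplicity greater than $e$ along $F$. Hence $(E,\mu^*G|_E)$ is not log canonical at the generic point of $F$. By adjunction, neither is $(X',E+\mu^*G)$. Since $D'=E$ near that point, the property follows.

Write $S=\{x_1,\ldots,x_s\}$. Choose a smooth connected curve $T$, a point $0\in T$, and a morphism $(\sigma_1,\ldots,\sigma_s)\colon T\to W^s$ which sends $0$ to $(x_1,\ldots,x_s)$ and whose image meets $(W^\circ)^s$. Let $p$ be a large integer and set $m=\lfloor ep/\gamma\rfloor$. Our assumption on $\gamma$ gives
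\[
h^0(W,pH)=\frac{p^e(H^e\cdot W)}{e!}+O(p^{e-1})>s\binom{m+e}{e}.
\]
So there is a nonzero element of $\rmH^0(W,pH)\otimes\C(T)$ with multiplicity at least $m+1$ at each of the $\C(T)$-points $\sigma_i$. After multiplying by a power of a uniformizer, it is regular and nonzero at $0$. By Serre vanishing, the restriction map $\rmH^0(X,pH)\to\rmH^0(W,pH)$ has a linear section. Applying it, we obtain sections $f_t$ of $\cO(pH)$, for $t$ near $0$, none of which vanishes on $W$.

Set $G_t=(\gamma/p)\operatorname{div}(f_t)$. For general $t$, the divisor $D+G_t$ is not log canonical at $\sigma_i(t)$, by the first part of the proof. Log canonical thresholds are lower semicontinuous in families \cite[\S~9.5.D]{Laz}, so $D+G_0$ is not log canonical at $x_i$.
\end{proof}

\section{Adjoint series and Cayley--Bacharach sets}

In this section, we prove Theorem~\ref{thm:main}. We fix a smooth projective variety $X$ of dimension $n$, an ample divisor $H$ and a nonempty open subset $U$.

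\subsection{A theorem of Reider type}
\label{sec:reider}
For $1\leq e\leq n$, let $\alpha_e\geq1$ be the minimum of $H^e\cdot V$ over the irreducible subvarieties $V$ of dimension $e$ that meet $U$. Given a real number $\beta>0$ and $e\geq2$, let $b_e$ be the least positive integer such that
\begin{equation}
\label{eq:blocksize}
\alpha_e\,b_e^{\,e-1}\geq(e\beta)^e,
\end{equation}
and set $b(\beta)\coloneqq b_2+\cdots+b_n$.

\begin{theorem}
\label{thm:reider}
Let $L$ be a divisor such that $L-dH$ is nef, and let $Z\subset U$ be a Cayley--Bacharach set for $K_X+L$. If $|Z|+b(\beta)<d\beta$, then there is an irreducible curve $C$ such that $H\cdot C<\beta$ and
\[
|Z\cap C|\left(\frac{\beta}{H\cdot C}-1\right)\geq d\beta-|Z|-b(\beta).
\]
\end{theorem}

In the proof we use effective $\Q$-divisors $D$ that are numerically proportional to $H$. We write $D\equiv c(D)H$ and call $c(D)$ the \emph{cost} of $D$. Set
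\[
Z(D)\coloneqq\{x\in Z\mid D\text{ is log canonical at }x\}.
\]
This set can only shrink when $D$ increases. We say that $D$ has \emph{level $e$} if $Z(D)\neq\emptyset$ and $\dim W_x(D)\leq e$ for all $x\in Z(D)$. The zero divisor has level $n$.

\begin{lemma}
\label{lem:tie}
Suppose that $Z(D)\neq\emptyset$, and let $W$ have the largest dimension among the centers $W_x(D)$ for $x\in Z(D)$. There is a divisor $D'\geq D$, of cost arbitrarily close to $c(D)$, such that $Z(D')\neq\emptyset$ and $W_x(D')=W$ for all $x\in Z(D')$.
\end{lemma}

\begin{proof}
A center $W_y(D)$ different from $W$ does not contain $W$. For large $p$ there is therefore a divisor $G\in|pH|$ that contains all such centers and does not contain $W$. By Lemma~\ref{lem:threshold}, we can take $D'=D+tG$ for any small rational $t>0$.
\end{proof}

The next proposition is the main step. Apart from a bounded loss, the cost of lowering the level is proportional to the number of points that are removed for good.

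\begin{proposition}
\label{prop:descent}
Let $D$ have level $e\geq1$, and let $\varepsilon>0$.
\begin{enumerate}
\item If $e\geq2$, there is a divisor $D^+\geq D$ of level $e-1$ with
\[
c(D^+)\leq c(D)+\frac{|Z(D)|-|Z(D^+)|+b_e}{\beta}+\varepsilon.
\]
\item If $e=1$ and $D$ does not have level $0$, there are an irreducible curve $C$ and a divisor $D^+$ of level $0$ with
\[
c(D^+)\leq c(D)+\frac{|Z(D)\cap C|}{H\cdot C}+\varepsilon.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), we repeat the following procedure. If $D$ has level $e-1$, we stop. Otherwise, by Lemma~\ref{lem:tie} and at an arbitrarily small cost, we arrange that all points of $Z(D)$ have the same center $W$, of dimension $e$. Note that $W$ meets $U$. Choose a subset $S\subseteq Z(D)$ with $\min\{b_e,|Z(D)|\}$ elements, and a rational number $\gamma$ slightly larger than $b_e/\beta$. By \eqref{eq:blocksize},
\[
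\gamma^e(H^e\cdot W)>\frac{\alpha_e\,b_e^{\,e}}{\beta^e}\geq e^e\,b_e\geq e^e|S|.
\]
Let $G\equiv\gamma H$ be given by Lemma~\ref{lem:block}. For $x\in Z(D)$, let $c_x$ be the threshold of Lemma~\ref{lem:threshold}(2), and let $c\in(0,\infty]$ be the largest of these thresholds. We have $c_x<1$ for $x\in S$. There are two cases.
\begin{itemize}
\item If $c\leq1$, then $Z(D+cG)$ consists of the points with $c_x=c$, and their centers are strictly contained in $W$. So $D+cG$ has level $e-1$, and we stop. This last round costs at most $\gamma$.
\item If $c>1$, then $S\neq Z(D)$, and hence $|S|=b_e$. The divisor $D+G$ has level $e$, and $Z(D+G)\subseteq Z(D)\setminus S$. We replace $D$ by $D+G$ and start again. This round costs $\gamma$ and removes at least $b_e$ points.
\end{itemize}
There are at most $|Z|$ rounds, so the small errors can be chosen to add up to less than $\varepsilon$. Summing the costs proves (1).

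For (2), Lemma~\ref{lem:tie} lets us assume that all points of $Z(D)$ have the same center $C$, which is a curve. Apply Lemma~\ref{lem:block} with $S=Z(D)$ and with $\gamma$ slightly larger than $|S|/(H\cdot C)$. All thresholds are less than $1$, and we conclude as in the first case above.
\end{proof}

\begin{lemma}
\label{lem:isolate}
With $L$ and $Z$ as in Theorem~\ref{thm:reider}, every divisor of level $0$ has cost at least $d$.
\end{lemma}

\begin{proof}
Suppose that $D$ has level $0$ and $c(D)<d$. By Lemma~\ref{lem:tie}, we may assume that $Z(D)=\{x\}$ and $W_x(D)=\{x\}$. Let $pH$ be very ample, let $G\in|pH|$ be general among the members through $x$, and choose a rational number $0<t<1$ with $c(D)+tp<d$. The divisor $D+tG$ is not log canonical at any point of $Z$. The same is then true of
\[
D'=(1-\eta)D+tG
\]
for small rational $\eta>0$. On the other hand, $(1-\eta)D$ is klt near $x$, so by Bertini's theorem $D'$ is klt on a punctured neighborhood of $x$.

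Thus the scheme defined by $\cJ(D')$ contains $Z$ and has $x$ as an isolated point. Since $L-D'$ is ample, Nadel's theorem gives a section of $K_X+L$ that vanishes on $Z\setminus\{x\}$ and not at $x$. This contradicts the Cayley--Bacharach property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reider}]
Fix $\varepsilon>0$ with $(|Z|+b(\beta))/\beta+2\varepsilon<d$. Starting from the zero divisor and applying Proposition~\ref{prop:descent}(1) for $e=n,\ldots,2$, we obtain a divisor $D$ of level $1$ with
\[
c(D)\leq\frac{|Z|-|Z(D)|+b(\beta)}{\beta}+\varepsilon<d.
\]
By Lemma~\ref{lem:isolate}, it does not have level $0$. Proposition~\ref{prop:descent}(2) and the same lemma give a curve $C$ such that, with $s=|Z(D)\cap C|$,
\[
d\leq\frac{|Z|-s+b(\beta)}{\beta}+\frac{s}{H\cdot C}+2\varepsilon.
\]
Equivalently,
\[
s\left(\frac{\beta}{H\cdot C}-1\right)\geq d\beta-|Z|-b(\beta)-2\beta\varepsilon>0.
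\]
In particular $H\cdot C<\beta$, and we may replace $s$ by the larger number $|Z\cap C|$. The curve may depend on $\varepsilon$, but the pair of integers $(|Z\cap C|,H\cdot C)$ takes finitely many values. Letting $\varepsilon$ tend to $0$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\beta=\alpha$ and $L=dH$. Since $2^{e-1}\geq e$, inequality \eqref{eq:blocksize} holds with $2e\alpha^2$ in place of $b_e$. If $\alpha_e\geq\alpha$, it holds with $2e\alpha$. As $\sum_{e=2}^n2e<n(n+1)$, in both cases we get $b(\alpha)<\delta\alpha$.

If a set of at most $(d-\delta)\alpha$ points of $U$ were not separated, it would contain a Cayley--Bacharach set $Z$ with $|Z|+b(\alpha)<d\alpha$. Theorem~\ref{thm:reider} would then give a curve of degree less than $\alpha$ that meets $Z$, contrary to our assumption.

Finally, suppose that $H$ is globally generated, so that it defines a finite morphism. Let $V$ have dimension $e$ and let $x\in V\cap U$. Intersecting $V$ with $e-1$ general members of $|H|$ through $x$ gives an effective $1$-cycle of degree $H^e\cdot V$ with a component through $x$. Hence $H^e\cdot V\geq\alpha$.
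\end{proof}

\subsection{Covering gonality of hypersurfaces}

\begin{proposition}
In the situation of Theorem~\ref{thm:main}, suppose that $n\geq2$. Every smooth $Y\in|dH|$ that meets $U$ satisfies $\covgon(Y)>(d-\delta)\alpha$.
\end{proposition}

\begin{proof}
Let $C$ be the normalization of a general member of a covering family, and suppose that it has a pencil of degree $k\leq(d-\delta)\alpha$. A general fiber of the pencil maps injectively to $U$ and avoids the divisor $R$ in \eqref{eq:adjunction}. Since $K_Y=(K_X+dH)|_Y$, Theorem~\ref{thm:main} shows that $K_C$ separates this fiber. This contradicts the Riemann--Roch theorem.
\end{proof}

\section{Finite subschemes of abelian varieties}

\subsection{Subschemes of exponential length}
We start from the following consequence of \cite{EGFSa, EGFSb}. Degrees of subvarieties of abelian varieties are also the subject of the work of Engel and Schreieder \cite{ES}, and we claim no novelty for the statement. A short derivation is given in Appendix~\ref{app:degrees}.

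\begin{proposition}
\label{prop:degrees}
There is an integer $n_0\geq3$ with the following property. If $(B,\theta_B)$ is a very general principally polarized abelian variety of dimension $n\geq n_0$, then every subvariety of positive dimension has degree at least $\exp(n/3)$ with respect to $\theta_B$.
\end{proposition}

We use the same symbol for a polarization and for a line bundle that represents it. To pass from distinct points to arbitrary subschemes, we use Skoda's theorem as in \cite{EL}.

\begin{proposition}
\label{prop:separating}
With $B$ as above, the line bundle $t\theta_B$ is $k$-separating for all integers $t\geq2n^3$ and $1\leq k\leq\exp(n/3)$.
\end{proposition}

\begin{proof}
Set $d=n(n+1)+2$. By Proposition~\ref{prop:degrees} and Theorem~\ref{thm:main} with $\alpha=k$, the bundle $d\theta_B$ separates any set of at most $2k$ points.

Let $Z$ have length at most $k$, and let $\mathfrak b\subseteq\cI_Z$ be the base ideal of the space of sections of $d\theta_B$ that vanish on $Z$. This space has codimension at most $k$, so it cannot have $k+1$ distinct base points. Thus $\mathfrak b$, and with it $\cJ(\mathfrak b^n)$, defines a finite scheme. By Skoda's theorem, the scheme defined by $\cJ(\mathfrak b^n)$ contains $Z$. Since $t\geq2n^3>nd$, Nadel's theorem shows that $t\theta_B$ separates it.
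\end{proof}

\subsection{Families of finite subschemes}
Let $A$ be an abelian variety. A \emph{family of length $k$} in $A$ consists of a smooth connected projective curve $T$ and a closed subscheme $\cZ\subset A\times T$ such that the projection $p\colon\cZ\to T$ is finite and flat of degree $k$. Set
\[
\Delta(\cZ)\coloneqq-\deg p_*\cO_{\cZ}.
\]
For a line bundle $M$ on $A$, denote by $M\cdot\cZ$ its degree on the $1$-cycle of $\cZ$. By Riemann--Roch,
\begin{equation}
\label{eq:RR}
\deg p_*(M|_{\cZ})=M\cdot\cZ-\Delta(\cZ).
\end{equation}
A finite base change multiplies both $\Delta(\cZ)$ and $M\cdot\cZ$ by its degree. After such a base change the family is \emph{split}, meaning that $\cZ_{\mathrm{red}}$ is the union of the graphs of distinct morphisms $x_1,\ldots,x_s\colon T\to A$.

If $M$ is $k$-separating, then $p_*(M|_\cZ)$ is globally generated, and so $\Delta(\cZ)\leq M\cdot\cZ$. This is the familiar positivity of tautological bundles on Hilbert schemes \cite{CG}; its arithmetic counterpart is the inequality between height and discriminant in \cite{Sil}. We need a version in which $M$ is pulled back by a homomorphism that may fail to be injective on $\cZ$, and may kill many of its tangent vectors.

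\begin{proposition}
\label{prop:families}
Let $\pi\colon A\to A'$ be a homomorphism of abelian varieties, let $M'$ be a $k$-separating line bundle on $A'$, and set $M=\pi^*M'$. Let $\cZ$ be a split family of length at most $k$. Suppose that $\pi x_i\neq\pi x_j$ unless $x_i-x_j$ is a constant torsion point. Then $\Delta(\cZ)\leq M\cdot\cZ$.
\end{proposition}

\begin{proof}
By \eqref{eq:RR}, we must show that $\cE=p_*(M|_\cZ)$ has nonnegative degree.

Assume first that the maps $\pi x_i$ are pairwise distinct. Let $F=\C(T)$. The generic fiber of $\cE$ is a direct sum $E=\bigoplus_iE^{(i)}$, where $E^{(i)}$ is free of rank one over the local ring $R_i$ of $\cZ_F$ at $x_i$. Call a subspace of $E$ \emph{decomposed} if it is the sum of its intersections with the $E^{(i)}$.

Let $E_0\subseteq E$ be the $F$-span of $\rmH^0(A',M')$. The scheme-theoretic image of $\cZ_F$ in $A'_F$ has length at most $k$ and one connected component for each $i$, and it is separated by $M'$. Therefore $E_0$ is decomposed, and it contains a generator of each $E^{(i)}$.

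Let $\Omega$ be the dual of the Lie algebra of $A$. For $w\in\Omega$, let $\widehat w$ be the endomorphism of $E$ that acts on $E^{(i)}$ as multiplication by the formal function $z\mapsto w(\log(z-x_i))$. These functions generate the maximal ideal of $R_i$. Let $E_j$ be the span of the subspaces $\widehat w_1\cdots\widehat w_lE_0$ for $l\leq j$, and set $E_{-1}=0$. Each $E_j$ is decomposed, and $E_j=E$ for large $j$. Denote by $\cE_j\subseteq\cE$ the subbundle with generic fiber $E_j$. The generic fiber of $\cE_j/\cE_{j-1}$ is spanned by the classes of the elements
\begin{equation}
\label{eq:generators}
\widehat w_1\cdots\widehat w_j\,f,\qquad w_1,\ldots,w_j\in\Omega,\quad f\in\rmH^0(A',M').
\end{equation}

We claim that these classes have no poles. Over a small analytic disk in $T$, each connected component of $\cZ$ lies over a small ball in $A$, and we lift it to the universal cover of $A$. Every $w\in\Omega$ then defines a holomorphic function $\widetilde w$ on $\cZ$ over the disk. Along $x_i$ we have $\widetilde w=\widehat w+w(\widetilde x_i)$, where $\widetilde x_i$ is the lift of $x_i$ and $w(\widetilde x_i)$ is a function on the disk. Since $E_{j-1}$ is decomposed, the difference between \eqref{eq:generators} and the holomorphic section $\widetilde w_1\cdots\widetilde w_j\,f$ is a meromorphic section of $\cE_{j-1}$. This proves the claim. Each $\cE_j/\cE_{j-1}$ is thus generically generated by global sections, and $\deg\cE\geq0$.

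Now consider the general case. Let $G\subseteq\ker\pi$ be the finite group generated by the differences $x_i-x_j$ with $\pi x_i=\pi x_j$, and let $q\colon A\to A/G$ be the quotient. Let $\cZ'\subset(A/G)\times T$ be the scheme-theoretic image of $\cZ$. For a coherent sheaf $\cG$ on $\cZ'$, set
\[
\lambda(\cG)=\deg p_*(\cG\otimes M'),
\]
where $M'$ is pulled back to $\cZ'$. This is additive in exact sequences, and it does not change when $\cG$ is twisted by a numerically trivial line bundle. For every closed subscheme $Y\subseteq\cZ'$ we have $\lambda(\cO_Y)\geq0$. Indeed, the torsion of $\cO_Y$ over $T$ contributes its length, and the first case applies to the flat quotient.

The sheaf $q_*\cO_A$ is a direct sum of torsion line bundles $P_\chi$, so $q_*\cO_\cZ$ is a quotient of $\bigoplus_\chi P_\chi|_{\cZ'}$. The images of the partial sums give a filtration of $q_*\cO_\cZ$ with graded pieces of the form $P_\chi\otimes\cO_Y$. Hence $\deg\cE=\lambda(q_*\cO_\cZ)\geq0$.
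\end{proof}

\section{Curves on very general abelian varieties}

For $k\geq2$, set
\[
\epsilon(g,k)\coloneqq(\log k)^{9/2}\sqrt{\frac{\log g}{g}}.
\]

\begin{theorem}
\label{thm:nef}
There are absolute constants $c_0$ and $g_0$ with the following property. Let $(A,\theta)$ be a very general principally polarized abelian variety of dimension $g\geq g_0$, and let $2\leq k\leq\exp(g^{1/9})$. Every family $\cZ$ of length $k$ in $A$ satisfies
\[
\Delta(\cZ)\leq c_0\,\epsilon(g,k)\,(\theta\cdot\cZ).
\]
\end{theorem}

This says that a certain class on the Hilbert scheme of $A$ is nef. It will therefore be enough to construct one abelian variety for which the inequality holds.

\subsection{Lattices with many short vectors}
\label{sec:lattices}
The vectors below are modeled on the minimal vectors of the Barnes--Wall lattices \cite{BW}. We modify the construction to obtain ranks that are not powers of two.

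Let $m\geq2$ be even, set $\sigma=2^{(m-2)/2}$, and fix $1\leq j\leq m$. Let $I\subset\F_2^m$ be the set of vectors whose first $j$ coordinates are not all zero, so that $|I|=2^m-2^{m-j}$. Equip $\R^I$ with the inner product
\[
\langle u,u'\rangle=\sigma^{-1}\sum_{x\in I}u_xu'_x.
\]
Given a linear form $\ell$ in the first $j$ coordinates and a polynomial function $q\colon\F_2^m\to\F_2$ of degree at most $2$, define $v\in\Z^I$ by
\[
v_x=\begin{cases}(-1)^{q(x)}&\text{if }\ell(x)=1,\\0&\text{otherwise.}\end{cases}
\]
We call these the \emph{short vectors}. A \emph{random} short vector is obtained by choosing $\ell$ and $q$ uniformly and independently.

\begin{lemma}
\label{lem:lattice}
The inner product of two short vectors is an integer. For $u\in\R^I\setminus\{0\}$ and a random short vector $v$, we have
\[
\mathbb E\,\langle v,u\rangle^2=\frac{\langle u,u\rangle}{2\sigma}
\quad\text{and}\quad
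\operatorname{Prob}\bigl(\langle v,u\rangle\neq0\bigr)\geq\frac16.
\]
\end{lemma}

\begin{proof}
The common support of two short vectors is empty or an affine space of dimension $a\geq m-2$. In the second case their inner product is $\Sigma/\sigma$, where $\Sigma=\sum_{x\in\F_2^a}(-1)^{q(x)}$ for some $q$ of degree at most $2$. In the expression
\[
\Sigma^2=\sum_y\sum_x(-1)^{q(x+y)+q(x)}
\]
the exponent is affine in $x$, so each inner sum is $0$ or $\pm2^a$. Hence $\sigma$ divides $\Sigma$.

The values of a random $q$ at any four distinct points are independent and uniform. Indeed, translate one of the points to $0$ and call the others $y_1,y_2,y_3$. There are linear forms $\ell'$ and $\ell''$ with $\ell'(y_1)=\ell'(y_2)=\ell''(y_3)=1$, and $(1+\ell')(1+\ell'')$ is $1$ at $0$ and vanishes at the other three points. So evaluation at the four points is surjective.

Each $x\in I$ satisfies $\ell(x)=1$ with probability $1/2$. Together with the independence of the signs, this gives the formula for the expectation. Moreover, with probability at least $1/2$, the set $\{\ell=1\}$ meets the support of $u$. For such an $\ell$, the random variable $Y=\langle v,u\rangle$ satisfies $\mathbb E\,Y^2>0$ and $\mathbb E\,Y^4\leq3(\mathbb E\,Y^2)^2$. By the Cauchy--Schwarz inequality, it is nonzero with probability at least $1/3$.
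\end{proof}

\subsection{Abelian varieties with many small projections}
Let $\Lambda\subseteq\Z^I$ be generated by the short vectors. By Lemma~\ref{lem:lattice}, it is an integral lattice of full rank.

\begin{proposition}
\label{prop:projections}
Let $(B,\theta_B)$ be a principally polarized abelian variety. There are a principally polarized abelian variety $(P,\theta_P)$ of dimension $|I|\dim B$ and homomorphisms $\pi_v\colon P\to B$, for $v\in\Lambda$, such that a random short vector $v$ satisfies the following.
\begin{enumerate}
\item The expectation of the class $\pi_v^*\theta_B$ is $\theta_P/(2\sigma)$.
\item For every nontorsion point $y\in P$, we have $\pi_v(y)\neq0$ with probability at least $1/6$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $B=V/\Gamma$, and let $h$ be the Hermitian form of $\theta_B$. The imaginary part of the Hermitian form $h'=h\otimes\langle\,,\rangle$ on $V\otimes_\R\R^I$ is integral on $\Gamma\otimes\Lambda$. Choose a lattice $\Gamma'\supseteq\Gamma\otimes\Lambda$ that is maximal with this property. It is unimodular, because an alternating form remains integral when one vector of the dual lattice is adjoined. So $h'$ is a principal polarization on $P=(V\otimes_\R\R^I)/\Gamma'$.

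Set $\pi_v=\mathrm{id}\otimes\langle v,-\rangle$. For $\gamma'\in\Gamma'$ and $\gamma\in\Gamma$, we have
\[
\operatorname{Im}h(\pi_v\gamma',\gamma)=\operatorname{Im}h'(\gamma',\gamma\otimes v)\in\Z.
\]
Since $\Gamma$ is unimodular, $\pi_v(\Gamma')\subseteq\Gamma$, and $\pi_v$ defines a homomorphism $P\to B$. The Hermitian form of $\pi_v^*\theta_B$ is $h\otimes\langle v,-\rangle^2$, so (1) follows from Lemma~\ref{lem:lattice}.

The common kernel of the $\pi_v$ is finite, and $v\mapsto\pi_v(y)$ is additive. If $y$ is not torsion, the subgroup $\{v\in\Lambda\mid\pi_v(y)=0\}$ therefore has infinite index, and lies in a hyperplane. Lemma~\ref{lem:lattice} now gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
Set $n=\max\{n_0,\lceil3\log k\rceil\}$ and $t=2(n+1)^3$. Let $m$ be the largest even integer such that
\[
(2n+1)\,m\,2^m+n^2\leq g.
\]
For $g_0$ large we have $m\geq2$ and $n^2\leq g/2$. By maximality of $m$,
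\begin{equation}
\label{eq:sigma}
\sigma^2=2^{m-2}\geq\frac{g}{32(2n+1)(m+2)},\qquad\text{and}\qquad m\leq\log_2g.
\end{equation}

Every integer that is at least $n^2$ is a nonnegative combination of $n$ and $n+1$. So we can write $g=nr+(n+1)r'$ with $r,r'\geq m2^m$. Each integer $r\geq m2^m$ is a sum of numbers $2^m-2^i$ with $0\leq i<m$. To see this, subtract $2^m-2^i$ for each power $2^i$ in the binary expansion of $-r$ modulo $2^m$. What remains is a nonnegative multiple of $2^m-2^{m-1}$.

There is therefore a principally polarized product
\[
(A_0,\theta)=\prod_a(P_a,\theta_{P_a})
\]
of dimension $g$, where each $P_a$ is obtained by Proposition~\ref{prop:projections}, for this value of $m$, from a very general $B_a$ of dimension $n$ or $n+1$. By Proposition~\ref{prop:separating}, each $t\theta_{B_a}$ is $k$-separating.

Let $\cZ$ be a family of length $k$ in $A_0$, which we may assume to be split. For each factor $P_a$, choose $4n$ independent random short vectors. They define a homomorphism
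\[
\pi\colon A_0\to A'=\prod_aB_a^{4n}.
\]
Let $M'$ be the external product of the bundles $t\theta_{B_a}$ on all the factors of $A'$. It is $k$-separating. The nonnegative random variable $\pi^*M'\cdot\cZ$ has expectation $(2nt/\sigma)(\theta\cdot\cZ)$. Hence, with probability at least $1/2$,
\begin{equation}
\label{eq:cheap}
\pi^*M'\cdot\cZ\leq\frac{4nt}{\sigma}\,(\theta\cdot\cZ).
\end{equation}
If $x_i-x_j$ is not a constant torsion point, then it takes a value whose component in some $P_a$ is not torsion. So $\pi x_i=\pi x_j$ with probability at most $(5/6)^{4n}\leq k^{-2}$. There are fewer than $k^2/2$ pairs. Consequently, some $\pi$ satisfies both \eqref{eq:cheap} and the hypothesis of Proposition~\ref{prop:families}, and we get
\begin{equation}
\label{eq:special}
\Delta(\cZ)\leq\frac{4nt}{\sigma}\,(\theta\cdot\cZ).
\end{equation}

Consider the relative Hilbert scheme of $k$ points of the universal abelian variety over a connected fine moduli space with level structure. It is projective over the base, and the universal abelian variety carries a line bundle of class $2\theta$. By \eqref{eq:RR}, inequality \eqref{eq:special} says that a fixed rational combination of determinants of tautological bundles is nef on the fiber corresponding to $A_0$. It is then nef on a very general fiber \cite[Prop.~1.4.14]{Laz}, so \eqref{eq:special} holds for $A$. Finally, $n=O(\log k)$, and \eqref{eq:sigma} gives $4nt/\sigma\leq c_0\,\epsilon(g,k)$ for an absolute constant $c_0$.
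\end{proof}

\subsection{Gonality}

\begin{theorem}
\label{thm:curves}
Let $(A,\theta)$ be very general of dimension $g\geq g_0$, and let $C\subset A$ be an irreducible curve whose normalization has genus $h$ and gonality $k\leq\exp(g^{1/9})$. Then
\[
h-1+k\leq c_0\,\epsilon(g,k)\,(\theta\cdot C).
\]
\end{theorem}

\begin{proof}
As $A$ contains no rational curve, $k\geq2$. Let $f\colon\widetilde C\to\PP^1$ be a map of degree $k$ from the normalization, and let $\cZ$ be the image of $\widetilde C$ in $A\times\PP^1$. This is a family of length $k$ with $\theta\cdot\cZ=\theta\cdot C$. Since $p_*\cO_\cZ$ is a subsheaf of $f_*\cO_{\widetilde C}$ of the same rank,
\[
\Delta(\cZ)\geq-\deg f_*\cO_{\widetilde C}=h-1+k.
\]
Now apply Theorem~\ref{thm:nef}.
\end{proof}

\begin{theorem}
\label{thm:covering}
Let $(A,\theta)$ be very general of sufficiently large dimension $g$, and let $Y\subsetneq A$ be a smooth irreducible subvariety with $\dim Y\geq g/2+1$. Then $\covgon(Y)>\exp(g^{1/10})$.
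\end{theorem}

\begin{proof}
Since $A$ is simple, the normal bundle of $Y$ is ample, and the restriction $\rmH^i(A,\Z)\to\rmH^i(Y,\Z)$ is bijective for $i\leq2\dim Y-g$ \cite{Som, Deb}. This applies to $i=2$. The N\'eron--Severi group of $A$ is generated by $\theta$, so the ample class $K_Y$ is a positive integer multiple of $\theta|_Y$.

By \eqref{eq:adjunction}, a general member $C$ of a covering family satisfies $\theta\cdot C\leq2h-2$. If its gonality $k$ were at most $\exp(g^{1/10})$, then
\[
c_0\,\epsilon(g,k)\leq c_0\,g^{-1/20}\sqrt{\log g}\leq\tfrac12
\]
for large $g$. Theorem~\ref{thm:curves} would give $h-1+k\leq h-1$, which is absurd.
\end{proof}

\section{Further results and questions}

We end by checking that the main term in Theorem~\ref{thm:main} is optimal, and by recording what our arguments leave open.

\subsection{The number of separated points}
\label{sec:sharp}
Let $s(d)$ be the largest integer such that $K_X+dH$ separates every set of $s(d)$ distinct points of $X$.

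\begin{proposition}
Let $C\subset X$ be an irreducible curve of least degree, and set $\alpha=H\cdot C$. For all large $d$,
\[
\alpha d-n(n+1)\alpha^2\leq s(d)\leq\alpha d+K_X\cdot C+1.
\]
\end{proposition}

\begin{proof}
The lower bound is Theorem~\ref{thm:main}. For the upper bound, choose the points on $C$, and note that a line bundle of degree $a\geq0$ on $C$ has at most $a+1$ independent sections.
\end{proof}

The dependence of $\delta$ on $\alpha$ comes from subvarieties of dimension at least two whose degree is smaller than $\alpha$.

\begin{question}
Does Theorem~\ref{thm:main} hold for every ample $H$ with a constant $\delta$ that depends only on $n$?
\end{question}

\subsection{Curves of large degree}
\label{sec:allcurves}
Theorem~\ref{thm:curves} restricts the gonality of a curve only when its degree is not too large compared to its genus. Multiplication by an integer increases the degree without increasing the genus or the gonality, so curves outside this range always exist. We do not know the answer to the following.

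\begin{question}
Does the least gonality of a curve on a very general abelian variety of dimension $g$ grow faster than every polynomial in $g$?
\end{question}

\appendix

\section{Degrees of subvarieties}
\label{app:degrees}

Let $N_n$ be the least positive multiple of the minimal class $\theta^{n-1}/(n-1)!$ that is algebraic on a very general principally polarized abelian variety of dimension $n$. Here we deduce Proposition~\ref{prop:degrees} from the criterion of Engel, de Gaay Fortman and Schreieder.

\subsection{The matroidal criterion}
Let $G$ be a connected simple oriented graph with $n+1$ vertices, and let $p$ be a prime. Let $R$ be the group algebra of $\rmH^1(G,\F_p)$ over $\F_p$. For an edge $e$, let $t_e\in R$ be the group element given by the cochain dual to $e$. A \emph{solution} is a family $(b_e)$ of elements of $R$ such that
\[
\sum_ea_e(t_e-1)\,b_e=0\quad\text{for every coboundary }(a_e).
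\]
The criterion states that if there is no solution in which every $b_e$ has augmentation $1$, then $p$ divides $N_n$. It is proved in \cite{EGFSa}, and we use the formulation of \cite[\S\S~2.2--2.3]{EGFSb}. Furthermore, $N_n$ divides $N_{n+1}$ \cite[\S~1]{EGFSb}.

\subsection{Complete bipartite graphs}
For $p=2$ and $p=3$, the following lemma appears in \cite{EGFSa}.

\begin{lemma}
\label{lem:bipartite}
The graph $K_{3,2p-1}$ has no solution in which every $b_e$ has augmentation $1$.
\end{lemma}

\begin{proof}
Set $l=2p-1$, and orient all edges towards the $l$ vertices of valence three. The algebra $R$ is generated by elements $t_j,s_j,r_j$, for $1\leq j\leq l$, whose $p$-th powers are $1$, subject to $t_js_jr_j=1$ and $\prod t_j=\prod s_j=1$. A solution gives elements $a_j,b_j,c_j$ such that
\begin{gather}
\sum_j(t_j-1)a_j=0,\qquad\sum_j(s_j-1)b_j=0,\label{eq:big}\\
(t_j-1)a_j+(s_j-1)b_j+(r_j-1)c_j=0.\label{eq:small}
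\end{gather}
Suppose that all of them have augmentation $1$. Let $S=\F_p[x_1,\ldots,x_l]/(x_1^2,\ldots,x_l^2)$, let $e_i\in S$ be the elementary symmetric polynomials, and set $Q=S/(e_1+\cdots+e_l)$. Denote by a bar the homomorphism $R\to Q$ given by $t_j\mapsto1+x_j$ and $s_j\mapsto1$.

Fix $i\neq j$. Deform this homomorphism over $Q[\varepsilon]/(\varepsilon^2)$ by sending $s_j$ to $1-\varepsilon$ and $s_i$ to $1+\varepsilon$. The second equation of \eqref{eq:big} gives $\bar b_i=\bar b_j$. This common value $b$ is a unit of the local ring $Q$.

Next, reduce this deformation modulo $x_j$, and also multiply the images of $t_j$ and $t_i$ by $1+\varepsilon$ and $1-\varepsilon$, respectively. Then $r_j$ maps to $1$, and \eqref{eq:small} gives $\bar a_j\equiv b$ modulo $x_j$. Thus $x_j\bar a_j=x_jb$, and the first equation of \eqref{eq:big} shows that $e_1=0$ in $Q$.

So $e_1=u\,(e_1+\cdots+e_l)$ for some $u\in S$. Comparing linear terms shows that $u$ is a unit. Hence $e_1+\cdots+e_l$ lies in the homogeneous ideal $(e_1)$, and so does $e_p$. Consider the linear form on $S$ that sums the coefficients of the monomials of degree $p$. It vanishes on $(e_1)$, because a squarefree monomial of degree $p-1$ omits exactly $p$ variables. Its value on $e_p$ is $\binom{2p-1}{p}\equiv1\pmod p$. This is a contradiction.
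\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degrees}]
The graph in Lemma~\ref{lem:bipartite} has $2p+2$ vertices. So $N_n$ is divisible by all primes $p\leq(n-1)/2$, and the prime number theorem gives $N_n\geq\exp(n/3)$ for large $n$. On a very general $B$, the class of every $1$-cycle is an integer multiple of the minimal class, and hence its degree is divisible by $N_n$. For a subvariety $V$ of dimension $e\geq1$, apply this to the $1$-cycle $\theta_B^{e-1}\cdot V$, whose degree is positive.
\end{proof}

\end{document}
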